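# Strict convexity and Gaussian fluctuations for the shortest cycle through a proportion of random points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the length $L_n(\delta)$ of the shortest cycle through a proportion $\delta\in(0,1)$ of $n$ uniform random points in a square of area $n$. Aldous and Krikun showed that $L_n(\delta)/n$ converges to a convex function $F(\delta)$, and left the behavior of the variance open. We prove that $F$ is strictly convex and continuously differentiable, that $\operatorname{Var}L_n(\delta)/n$ has a positive limit, and that $L_n(\delta)$ is asymptotically normal, for every $\delta\in(0,1)$. The quota on the number of points couples distant parts of the square, and the problem is not convex. We show that the quota can nevertheless be replaced by a penalty whose weight tends to zero. It follows that $L_n(\delta)$ fluctuates like its Lagrangian relaxation at the deterministic multiplier $F'(\delta)$. We also show that nearly optimal cycles spread evenly over the square, and we obtain limit theorems for the prize-collecting and orienteering problems.

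**Keywords:** $k$-traveling salesman problem, optimal value, central limit theorem, exact penalty, rounding of phase transitions

**MSC codes:** 60D05, 60F05, 90C27

## 1 Introduction

The $k$-traveling salesman problem asks for the shortest cycle through $k$ of $n$ given points, where the choice of the points is part of the problem. It is a basic model of routing when only some customers can be served (see Feillet, Dejax and Gendreau, 2005). For random points and $k=n$, the law of large numbers goes back to Beardwood, Halton and Hammersley (1959). Aldous and Krikun (2006) extended it to $k=\lceil\delta n\rceil$, and proposed the limiting average edge length $c(\delta)$ as an analog of the percolation function. Blanchard, Jacquillat and Jaillet (2022) determined the expected length of the path version up to constant factors for all $k$.

This paper determines the fluctuations in the plane when $k/n\to\delta\in(0,1)$. For the complete tour, the variance is known to be of order $n$ (Steele, 1981; Rhee, 1991). For the shortest path through $m$ points of an infinite Poisson process, which corresponds to $\delta=0$, the conjectured order is $m^{2/3}$. Aldous and Krikun (2006, Section 2.1) discuss these two extremes and add: "We will not even venture a conjecture for the asymptotic behavior of $\operatorname{var}(L_n(\delta))$." We show that the variance is asymptotic to a positive multiple of $n$, and that a central limit theorem holds. To our knowledge, even the order of the variance was unknown.

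The question is tied to the shape of $F(\delta)=\delta c(\delta)$. In convex stochastic programming, the limit law of an optimal value involves a maximum of a Gaussian process over the set of Lagrange multipliers (Shapiro, 1991). By analogy, a corner of $F$ could produce a limit that is not normal. A linear piece of $F$ would allow an optimal cycle to have different densities in different parts of the square. We prove that $F$ has neither corners nor linear pieces.

Uniqueness of the multiplier does not settle the matter, because a combinatorial problem has a duality gap. Patching two cycles along a line across the square costs order $\sqrt n$, which is the size of the fluctuations, so patching does not make the gap negligible. We instead place a penalized problem between the constrained problem and its relaxation. Exact penalties are classical (Zangwill, 1967). Here the differentiability of $F$ makes the penalty nearly exact even when its weight tends to zero. A vanishing penalty, in turn, has a negligible effect on the fluctuations.

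The last step uses the mechanism of Imry and Ma (1975) and Aizenman and Wehr (1990): in two dimensions, a Gaussian bulk fluctuation cannot stay below a fixed multiple of the perimeter. Dario, Harel and Peled (2021) give quantitative versions for spin systems. For the complete planar tour, Su (2026) studies the fluctuations through a refinement of the Efron–Stein inequality. There the length is written as a sum over subsquares plus a remainder, and is followed jointly with the number of points. Our treatment of the relaxed problem uses the same decomposition, and we claim no novelty for that scheme or for the case $\delta=1$. The contributions here are the regularity of $F$ at all densities and the limit theory under the quota.

Section 2 introduces the optimization problems. Section 3 gives the differentiability and convexity results, and Section 4 gives the limit distributions. Section 5 lists what remains open. All proofs are in the appendix.

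### Notation

Let $Q_s=[0,s)^2$. All squares are half-open, with sides parallel to the axes. For a finite set $\omega\subset\mathbb R^2$, write $\#\omega$ for its size and $\omega_B=\omega\cap B$. The set $\zeta_n$ consists of $n$ independent uniform points in $Q_{\sqrt n}$, and $\eta$ is a Poisson process of intensity one. The norm in $L^q$ is $\|\cdot\|_q$, convergence in distribution is $\Rightarrow$, and $Z$ is a standard normal variable.

## 2 The model

A *cycle* $\gamma$ in $\omega$ is a cyclically ordered list of distinct points of $\omega$. It has $N(\gamma)$ points and Euclidean length $|\gamma|$. Cycles with no points or one point have length zero, and a cycle with two points uses their segment twice. Deleting a point never increases the length. We write $N(\gamma;B)$ for the number of points of $\gamma$ in $B$, and say that $\gamma$ *visits* $B$ if $N(\gamma;B)\ge1$.

**Example 1 (Quota).** For $0\le k\le\#\omega$, let
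$$L(\omega,k)=\min\{|\gamma|:N(\gamma)=k\},\qquad L_n(\delta)=L(\zeta_n,\lceil\delta n\rceil).$$
We use the following result of Aldous and Krikun (2006, Theorem 1(a),(b)). For $0<\delta\le1$,
$$L_n(\delta)/n\to F(\delta)=\delta c(\delta)\quad\text{in }L^2.\tag{1}$$
The function $c$ is continuous and nondecreasing on $(0,1]$, the limit $c(0+)$ is positive, and $F$ is convex. We put $F(0)=0$ and $\lambda_c=c(0+)$.

**Example 2 (Prize collecting).** Suppose that each visited point pays a prize $\lambda\ge0$. The profit of a cycle and the optimal profit are
$$\Pi_\lambda(\gamma)=\lambda N(\gamma)-|\gamma|,\qquad V_\lambda(\omega)=\max_\gamma\Pi_\lambda(\gamma).$$
This is the Lagrangian relaxation of Example 1. Its limiting value per unit area is
$$p(\lambda)=\max_{0\le\delta\le1}\{\lambda\delta-F(\delta)\}.\tag{2}$$
The function $p$ is convex, and $p(\lambda)>0$ exactly when $\lambda>\lambda_c$.

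**Example 3 (Orienteering).** For $0<b<F(1)$, let $M_n(b)$ be the largest number of points of $\zeta_n$ on a cycle of length at most $bn$.

To connect these problems, we allow the total prize to be nonlinear. For a function $\varphi$ on the nonnegative integers, put
$$U_\varphi(\omega)=\max_\gamma\{\varphi(N(\gamma))-|\gamma|\}.$$
We call $\varphi$ a *$(\lambda,\varepsilon)$-schedule* if $|\varphi(i+1)-\varphi(i)-\lambda|\le\varepsilon$ for all $i$. In that case, deleting $z$ from an optimal cycle shows that
$$0\le U_\varphi(\omega\cup\{z\})-U_\varphi(\omega)\le\lambda+\varepsilon.\tag{3}$$

## 3 Differentiability properties

### 3.1 Small changes in the prize schedule

A small change in the schedule may move the optimal value by much more than $\sqrt n$, and we have no control over how it moves the optimal cycle. The first result shows that the centered value is stable all the same.

**Theorem 3.1.** *Let $\lambda>0$, $s_n\to\infty$ and $\varepsilon_n\to0$. Let $\varphi_n$ be a $(\lambda,\varepsilon_n)$-schedule, and put $U_n=U_{\varphi_n}(\eta_{Q_{s_n}})$. Then:*

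1. *If $\lambda\le\lambda_c$, then $\operatorname{Var}U_n=o(s_n^2)$.*
2. *If $\lambda>\lambda_c$, and $\mathcal P_n$ is a partition of $Q_{s_n}$ into congruent squares of side $r_n\to\infty$, then*
$$\operatorname{Var}\Big(U_n-\sum_{P\in\mathcal P_n}V_\lambda(\eta_P)\Big)=o(s_n^2).$$

The partition may consist of a single square. No rate is required of $\varepsilon_n$ or $r_n$. This matters in Section 4, where $\varepsilon_n$ depends on an unknown modulus of convexity.

### 3.2 The limiting value functions

**Theorem 3.2.**

1. *The function $p$ is continuously differentiable on $(0,\infty)$.*
2. *The function $p$ is strictly convex on $[\lambda_c,\infty)$.*
3. *The function $F$ is strictly convex on $[0,1]$ and continuously differentiable on $(0,1)$. Its derivative is an increasing bijection from $(0,1)$ onto $(\lambda_c,\infty)$, with inverse $p'$.*

Both of the first two parts use the fact that a change of prize is equivalent, after rescaling, to a change of intensity. In part 1, a corner of $p$ would give two nearby prizes different covariances with the number of points, contrary to Theorem 3.1. In part 2, rare squares of low intensity behave as if the prize were close to $\lambda_c$, where $p$ is not linear. These squares contribute curvature at every larger prize. Part 3 follows by duality. It includes the weaker statement that $c$ is strictly increasing, which is the planar case of Open Problem 2 of Aldous and Krikun (2006).

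**Corollary 3.3.** *Let $\lambda>0$, and let $\gamma_n$ be random cycles in $\zeta_n$ with $V_\lambda(\zeta_n)-\Pi_\lambda(\gamma_n)=o_P(n)$. Partition $Q_{\sqrt n}$ into congruent squares $B$ of side $\ell_n\to\infty$. Then*
$$\frac1n\sum_B\big|N(\gamma_n;B)-p'(\lambda)\ell_n^2\big|\to0\quad\text{in probability}.$$

**Example 1 (Quota, continued).** Take $\lambda=F'(\delta)$. By (1) and (2), the corollary applies to any cycle through $\lceil\delta n\rceil$ points whose length is within $o(n)$ of the minimum. Such a cycle visits a proportion close to $\delta$ of the points in most squares, at any diverging scale.

**Example 2 (Prize collecting, continued).** With a single square, the corollary shows that the proportion of points served converges to $p'(\lambda)$ for every prize. This limit is continuous in $\lambda$, so the model has no first-order transition.

## 4 Asymptotic distributions

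### 4.1 The relaxed problem

**Theorem 4.1.** *Let $\lambda>\lambda_c$. Then:*

1. *The limit $\tau^2(\lambda)=\lim_{s\to\infty}s^{-2}\operatorname{Var}V_\lambda(\eta_{Q_s})$ exists, and*
$$\sigma^2(\lambda)=\tau^2(\lambda)-\tfrac14\big(p(\lambda)+\lambda p'(\lambda)\big)^2$$
*is positive and continuous in $\lambda$.*
2. *We have $n^{-1}\operatorname{Var}V_\lambda(\zeta_n)\to\sigma^2(\lambda)$ and $n^{-1/2}\big(V_\lambda(\zeta_n)-EV_\lambda(\zeta_n)\big)\Rightarrow\sigma(\lambda)Z$.*

The subtracted term is the part of the Poisson variance that is explained by the number of points.

### 4.2 The constrained problem

Fix $\delta\in(0,1)$ and integers $k_n$ with $k_n/n\to\delta$. Put $\lambda=F'(\delta)$. For $0<\varepsilon<\lambda$, define
$$g_\pm(\varepsilon)=p(\lambda\pm\varepsilon)-p(\lambda)\mp\varepsilon p'(\lambda).\tag{4}$$
Both numbers are positive by Theorem 3.2. Hence any sequence $\varepsilon_n$ that tends to zero slowly enough satisfies, for large $n$,
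$$\min\{g_+(\varepsilon_n),g_-(\varepsilon_n)\}>3n^{-1/16}+|k_n/n-\delta|.\tag{5}$$

**Theorem 4.2.** *Suppose that $\varepsilon_n\to0$ satisfies (5), and let $\varphi_n(i)=\lambda i-\varepsilon_n|i-k_n|$. Then*
$$\big\|\lambda k_n-L(\zeta_n,k_n)-U_{\varphi_n}(\zeta_n)\big\|_2=O(n^{3/8}).$$

The function $\varphi_n$ is a $(\lambda,\varepsilon_n)$-schedule, so Theorem 3.1 applies to it. This gives the main result.

**Theorem 4.3.** *Let $k_n/n\to\delta\in(0,1)$, $\lambda=F'(\delta)$ and $L_n=L(\zeta_n,k_n)$. Then:*

1. *$\operatorname{Var}\big(L_n+V_\lambda(\zeta_n)\big)=o(n)$.*
2. *$n^{-1}\operatorname{Var}L_n\to\sigma^2(\lambda)\in(0,\infty)$.*
3. *$n^{-1/2}(L_n-EL_n)\Rightarrow\sigma(\lambda)Z$.*

Part 1 is an envelope theorem for the fluctuations. It shows that the gap $L_n-\lambda k_n+V_\lambda(\zeta_n)$ is deterministic up to $o(\sqrt n)$, although the gap itself is not shown to be that small.

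**Example 3 (Orienteering, continued).** The events $\{M_n(b)\ge k\}$ and $\{L(\zeta_n,k)\le bn\}$ coincide, so the limit theorem can be inverted.

**Corollary 4.4.** *Let $0<b<F(1)$, $\delta=F^{-1}(b)$ and $\lambda=F'(\delta)$. Let $k_n$ be the largest $k$ with $EL(\zeta_n,k)\le bn$. Then $k_n/n\to\delta$, and*
$$n^{-1/2}\big(M_n(b)-k_n\big)\Rightarrow\lambda^{-1}\sigma(\lambda)Z.$$

## 5 Conclusion

In the plane, the shortest cycle through a fixed proportion of uniform random points has variance of order $n$ and a normal limit. Its limiting cost is strictly convex and continuously differentiable, so each quota corresponds to exactly one prize, and the two problems have the same fluctuations up to sign.

The results have several limits. They give no rate of convergence, and the centering is by the mean rather than by $nF(\delta)$. They do not determine the exponent of $c(\delta)-c(0+)$ as $\delta\to0$. The proof also requires the perimeter of a square to be comparable to the square root of its area, so it does not extend to higher dimensions.

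## Appendix A: Proofs

We assume throughout that no point lies on a line containing a side of one of the squares under consideration. This holds almost surely. Constants $C$ may change from line to line. They may depend on $\lambda$ and on the parameters $\Lambda,K$ below, but not on $n$ or on side lengths.

Regard a cycle as a closed polygonal curve, and let $|\gamma\cap B|$ be its length in $B$, counted with multiplicity. Put
$$\Pi_\lambda(\gamma;B)=\lambda N(\gamma;B)-|\gamma\cap B|.$$
These quantities sum to $\Pi_\lambda(\gamma)$ over any partition of a square containing $\gamma$.

The first lemma collects standard operations on cycles. Parts 1 and 2 use the boundary argument of Karp (1977). Part 3 is Lemma 2(c) of Aldous and Krikun (2006).

**Lemma A.1.** *Let $\gamma$ be a cycle in $\omega$.*

1. *For a square $B$ of side $\ell$, we have $\Pi_\lambda(\gamma;B)\le V_\lambda(\omega_B)+8\ell$. If $\gamma$ does not visit $B$, then $\Pi_\lambda(\gamma;B)\le0$.*
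2. *Let $\mathcal A$ be a family of disjoint squares of side $\ell$, each visited by $\gamma$. For each $B\in\mathcal A$, let $\gamma_B$ be any cycle with points in $B$. There is a cycle whose points are those of the $\gamma_B$ and those of $\gamma$ outside $\bigcup\mathcal A$, with length at most*
$$|\gamma|+\sum_{B\in\mathcal A}\big(|\gamma_B|-|\gamma\cap B|+9\ell\big).$$
3. *Partition $Q_s$ into congruent squares of side $r$, and take one cycle in each. There is a cycle through the union of their points whose length exceeds the sum of their lengths by at most $C_0s^2/r$, where $C_0$ is an absolute constant.*

*Proof.* A connected multigraph with even degrees has an Euler circuit. Shortcutting the circuit gives a cycle through any chosen subset of its vertices, with length at most the total length of the graph.

Part 1 is immediate if $\gamma$ does not visit $B$ or lies inside $B$. Otherwise, cut $\gamma$ wherever it meets $\partial B$, keep the arcs inside $B$, and add $\partial B$. The resulting graph is connected. Its vertices of odd degree lie on $\partial B$ and are even in number. Join them in consecutive pairs by extra copies of disjoint arcs of $\partial B$. All degrees are now even, and the added length is at most $8\ell$. Thus the points of $\gamma$ in $B$ lie on a cycle of length at most $|\gamma\cap B|+8\ell$.

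For part 2, if $\gamma$ lies inside one square of $\mathcal A$, take the corresponding $\gamma_B$. Otherwise $\gamma$ meets every $\partial B$. For each $B\in\mathcal A$, delete the arcs inside $B$ and add $\partial B$. The graph stays connected, because both ends of each deleted arc lie on the boundary that was added. The deletions in $B$ change the parity at an even number of points of $\partial B$, and we restore it by pairing these points as above. Finally, attach each nonempty $\gamma_B$ to $\partial B$ by a doubled segment of total length at most $\ell$. ∎

**Lemma A.2.** *Let $\varphi$ be a $(\lambda,\varepsilon)$-schedule and $B$ a square of side $\ell$. Let $\omega,\omega'\subset B$ and $\xi\subset B^c$ be finite. Suppose that some optimal cycle for $U_\varphi(\omega\cup\xi)$ visits $B$, or that $\omega'=\varnothing$. Then*
$$U_\varphi(\omega\cup\xi)-V_\lambda(\omega)\le U_\varphi(\omega'\cup\xi)-V_\lambda(\omega')+17\ell+\varepsilon(\#\omega+\#\omega').$$

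*Proof.* Suppose that an optimal cycle $\gamma$ visits $B$. Use Lemma A.1(2) to replace its part in $B$ by an optimal cycle for $V_\lambda(\omega')$. By Lemma A.1(1), the new cycle $\tilde\gamma$ satisfies
$$\Pi_\lambda(\tilde\gamma)\ge\Pi_\lambda(\gamma)-V_\lambda(\omega)+V_\lambda(\omega')-17\ell.$$
The function $i\mapsto\varphi(i)-\lambda i$ is $\varepsilon$-Lipschitz, and $|N(\tilde\gamma)-N(\gamma)|\le\#\omega+\#\omega'$. The claim follows.

If no optimal cycle visits $B$, then $U_\varphi(\omega\cup\xi)=U_\varphi(\xi)$. The claim for $\omega'=\varnothing$ then follows from $V_\lambda(\omega)\ge0$. ∎

We say that a functional $H$ has *increments bounded by $\Lambda$* if $|H(\omega\cup\{z\})-H(\omega)|\le\Lambda$ for all $\omega$ and $z$.

**Lemma A.3.** *Let $B$ be a square of side $\ell\ge1$, and let $q\ge1$. There is a constant $C_q$, depending only on $q$, such that:*

1. *If $H$ has increments bounded by $\Lambda$, then $\|H(\eta_B)-EH(\eta_B)\|_q\le C_q\Lambda\ell$.*
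2. *For every $\lambda\ge0$, $\|V_\lambda(\eta_B)-p(\lambda)\ell^2\|_q\le C_q(1+\lambda)\ell$.*

*Proof.* Let $\nu=\#\eta_B$. Given $\nu$, the points are independent, and moving one of them changes $H$ by at most $2\Lambda$. The bounded differences inequality gives $\|H-E[H\mid\nu]\|_q\le C_q\Lambda\|\sqrt\nu\|_q$. Also, $E[H\mid\nu]$ is a $\Lambda$-Lipschitz function of $\nu$. Since $\nu$ is Poisson with mean $\ell^2$, part 1 follows.

The function $L(\zeta_n,k)$ is nondecreasing in $k$, and $F$ is continuous. Therefore (1) implies
$$E\max_{0\le k\le n}\big|L(\zeta_n,k)/n-F(k/n)\big|\to0.\tag{A.1}$$
Hence $V_\lambda(\zeta_n)/n\to p(\lambda)$ in $L^1$.

Couple $\zeta_n$ and $\eta_{Q_{\sqrt n}}$ as initial segments of one sequence of uniform points. By (3), their values of $V_\lambda$ differ by at most $\lambda\sqrt n$ in $L^1$. Using also monotonicity in $s$, we obtain $s^{-2}EV_\lambda(\eta_{Q_s})\to p(\lambda)$.

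Parts 1 and 3 of Lemma A.1 give
$$|EV_\lambda(\eta_{Q_{m\ell}})-m^2EV_\lambda(\eta_B)|\le(8+C_0)m^2\ell.$$
Dividing by $m^2$ and letting $m\to\infty$ yields $|EV_\lambda(\eta_B)-p(\lambda)\ell^2|\le(8+C_0)\ell$. Now apply part 1. ∎

**Lemma A.4.** *Partition $Q_s$ into squares of side $\ell\ge1$. Let $\gamma$ be a random cycle in $\eta_{Q_s}$, and let $u$ be the expected proportion of squares that it does not visit. Then*
$$p(\lambda)\,u\le p(\lambda)-s^{-2}E\Pi_\lambda(\gamma)+C/\ell.$$

*Proof.* By Lemma A.1(1),
$$\Pi_\lambda(\gamma)\le p(\lambda)\ell^2\,\#\{B\text{ visited}\}+\sum_B\big(|V_\lambda(\eta_B)-p(\lambda)\ell^2|+8\ell\big).$$
Take expectations and use Lemma A.3(2). ∎

The next lemma is a finite-volume form of the Aizenman–Wehr argument, based on the decomposition used by Efron and Stein (1981).

Given $s_n\to\infty$, let $J_n=\lfloor\log_2s_n\rfloor$. For $0\le j\le J_n$, let $\mathcal D_j$ be the partition of $Q_{s_n}$ into squares of side $\ell_j=2^{j-J_n}s_n\in[2^j,2^{j+1})$. We write $E_B$ for conditional expectation given the points outside $B$, and $\operatorname{avg}$ for an average over squares.

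**Lemma A.5.** *Let $X_n$ be functionals of $\eta_{Q_{s_n}}$ with increments bounded by $\Lambda$. Suppose that, for some $K>0$,*
$$\lim_{j\to\infty}\limsup_{n\to\infty}\ \operatorname*{avg}_{B\in\mathcal D_j}P\{X_n-E_BX_n<-K\ell_j\}=0.\tag{A.2}$$
*Then $\operatorname{Var}X_n=o(s_n^2)$.*

*Proof.* We suppress $n$ and put
$$\mathcal E_j=\operatorname*{avg}_{B\in\mathcal D_j}\ell_j^{-2}E(X-E_BX)^2.$$
Lemma A.3 gives $\mathcal E_j\le C$, and $\mathcal E_J=s^{-2}\operatorname{Var}X$.

Let $j\le j'$ and $B\in\mathcal D_{j'}$. Conditionally on the points outside $B$, the variable $X$ is a function of the independent configurations $\eta_b$, where $b\in\mathcal D_j$ and $b\subset B$. Write its Hoeffding decomposition as $X-E_BX=\sum_{S\ne\varnothing}X_S$, and put
$$Y_B=\sum_{\#S=1}X_S,\qquad R_B=\sum_{\#S\ge2}X_S.$$
Orthogonality gives
$$\sum_{b\subset B}E_B(X-E_bX)^2-E_B(X-E_BX)^2=\sum_{S\neq\varnothing}(\#S-1)E_BX_S^2\ge E_BR_B^2.$$
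Consequently
$$\operatorname*{avg}_{B\in\mathcal D_{j'}}\ell_{j'}^{-2}ER_B^2\le\mathcal E_j-\mathcal E_{j'}.\tag{A.3}$$
In particular, $\mathcal E_j$ is nonincreasing in $j$.

Every subsequence in $n$ has a further subsequence along which $\mathcal E_j\to e_j$ for all $j$. The $e_j$ decrease to a limit $e_\infty$. Since $s^{-2}\operatorname{Var}X\le\mathcal E_j$, it suffices to prove that $e_\infty=0$.

Take $j'=2j$ and $\ell=\ell_{2j}$, and define $v_B\ge0$ by $v_B^2=\ell^{-2}E_BY_B^2$. Then $v_B^2\le C$. Conditionally on the outside of $B$, the variable $Y_B$ is a sum of $4^j$ independent centered terms. The term indexed by $b$ is a functional of $\eta_b$ with increments bounded by $\Lambda$, so its third absolute moment is at most $C\ell_j^3$. After division by $\ell^3$, these moments sum to at most $C2^{-j}$.

Fix a smooth function $h:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,-K-1]$ and $0$ on $[-K,\infty)$. Put $\psi(v)=Eh(vZ)$. Lindeberg's replacement argument gives
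$$|E_Bh(Y_B/\ell)-\psi(v_B)|\le C2^{-j}.$$
Since $h$ is Lipschitz and $Y_B=X-E_BX-R_B$, inequality (A.3) yields
$$\operatorname*{avg}_BE\psi(v_B)\le\operatorname*{avg}_BP\{X-E_BX<-K\ell\}+C(\mathcal E_j-\mathcal E_{2j})^{1/2}+C2^{-j}.$$
The right side tends to zero as $n\to\infty$ and then $j\to\infty$.

For $v\ge\theta>0$ we have $\psi(v)\ge P\{Z\le-(K+1)/\theta\}>0$. Hence $v_B^2\le\theta^2+C_\theta\psi(v_B)$ for a constant $C_\theta$. By orthogonality and (A.3),
$$\mathcal E_{2j}\le\theta^2+C_\theta\operatorname*{avg}_BE\psi(v_B)+(\mathcal E_j-\mathcal E_{2j}).$$
Taking the same limits gives $e_\infty\le\theta^2$, and $\theta$ is arbitrary. ∎

**Proof of Theorem 3.1.** Write $\eta$ for the process in $Q_{s_n}$. By (3), all the functionals below have increments bounded by $\lambda+1$ for large $n$. We verify (A.2). Fix $j$, and let $B\in\mathcal D_j$ and $\ell=\ell_j$.

For part 1, we have $p(\lambda)=0$, so $EV_\lambda(\eta_B)\le C\ell$. Lemma A.2 with $\omega'=\varnothing$ gives
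$$E_BU_n\le U_{\varphi_n}(\eta\setminus B)+C\ell+\varepsilon_n\ell^2\le U_n+C\ell+\varepsilon_n\ell^2.$$
With $K=C+1$, the probabilities in (A.2) vanish for large $n$.

For part 2, let $S_n=\sum_PV_\lambda(\eta_P)$ and $X_n=U_n-S_n$. Call $B$ *good* for $\eta$ if the following three conditions hold:

- $B$ is contained in some $P\in\mathcal P_n$;
- some optimal cycle for $U_n$ visits $B$;
- some optimal cycle for $V_\lambda(\eta_P)$ visits $B$.

The first condition fails for a proportion at most $2\ell/r_n$ of the squares. An optimal cycle $\gamma$ for $U_n$ satisfies $\Pi_\lambda(\gamma)\ge V_\lambda(\eta)-\varepsilon_n\#\eta$. By Lemma A.1(3), optimal cycles in the squares $P$ can be merged into one cycle $\Gamma$ on the same points, with $\Pi_\lambda(\Gamma)\ge S_n-C_0s_n^2/r_n$. By Lemma A.3, both $\gamma$ and $\Gamma$ have expected profit at least $p(\lambda)s_n^2-o(s_n^2)$. Since $p(\lambda)>0$, applying Lemma A.4 to these two cycles gives
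$$\limsup_n\ \operatorname*{avg}_{B\in\mathcal D_j}P\{B\text{ is not good}\}\le C2^{-j}.$$

Let $\eta^B$ be obtained by replacing $\eta_B$ with an independent copy $\eta'_B$. Suppose that $B$ is good for both $\eta$ and $\eta^B$. Apply Lemma A.2 in both directions, first to $U_{\varphi_n}$ and then to $V_\lambda$ on $P$. The terms $V_\lambda(\eta_B)-V_\lambda(\eta'_B)$ cancel, leaving
$$|X_n(\eta)-X_n(\eta^B)|\le34\ell+\varepsilon_n(\#\eta_B+\#\eta'_B).$$
Therefore
$$\limsup_n\ \operatorname*{avg}_BP\{|X_n(\eta)-X_n(\eta^B)|>35\ell\}\le C2^{-j}.$$

By Lemma A.3 and Chebyshev's inequality, there is a constant $K_0$ such that $X_n(\eta^B)\ge E_BX_n-K_0\ell$ with conditional probability at least $1/2$ given $\eta$. It follows that
$$P\{X_n-E_BX_n<-(35+K_0)\ell\}\le2P\{|X_n(\eta)-X_n(\eta^B)|>35\ell\}.$$
This proves (A.2). ∎

**Lemma A.6.** *Let $\lambda>\lambda_c$, and put*
$$W_s=s^{-1}\big(V_\lambda(\eta_{Q_s})-EV_\lambda(\eta_{Q_s}),\ \#\eta_{Q_s}-s^2\big).$$
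*As $s\to\infty$, the covariance matrix $\Sigma(s)$ of $W_s$ converges to a matrix*
$$\Sigma=\begin{pmatrix}\tau^2(\lambda)&\alpha(\lambda)\\ \alpha(\lambda)&1\end{pmatrix},$$
*and $W_s$ converges in distribution to the centered normal law with covariance $\Sigma$.*

*Proof.* Partition $Q_{mr}$ into $m^2$ squares of side $r$, and let $W_r^{(i)}$ be the corresponding independent copies of $W_r$. Put
$$\theta(r_0)=\sup_{r\ge r_0}\ \sup_{m\ge1}\Big\|W_{mr}-m^{-1}\sum_{i=1}^{m^2}W_r^{(i)}\Big\|_2.$$
The second coordinate of the difference is zero. Theorem 3.1(2) holds for every choice of sequences, so $\theta(r_0)\to0$ as $r_0\to\infty$.

Fix $r_0\ge1$, and take $m=\lfloor s/r_0\rfloor$ and $r=s/m$. The covariance matrices are bounded, so $\|\Sigma(s)-\Sigma(r)\|\le C\theta(r_0)$. By (3), $\Sigma(\cdot)$ is continuous, and $r\to r_0$ as $s\to\infty$. Hence
$$\limsup_{s\to\infty}\|\Sigma(s)-\Sigma(r_0)\|\le C\theta(r_0).$$
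This is the Cauchy criterion for $\Sigma(s)$.

Next take $m=\lfloor\sqrt s\rfloor$ and $r=s/m$. The vectors $W_r^{(i)}$ have bounded fourth moments, and their covariance tends to $\Sigma$. Lyapunov's theorem applies to $m^{-1}\sum_iW_r^{(i)}$, which differs from $W_s$ by $o(1)$ in $L^2$. ∎

**Proof of Theorem 3.2.** *Part 1.* Fix $\lambda>0$, and put $\alpha(\lambda)=0$ if $\lambda\le\lambda_c$. Theorem 3.1, Lemma A.6 and the Cauchy–Schwarz inequality show that
$$s^{-2}\operatorname{Cov}\big(V_\mu(\eta_{Q_s}),\#\eta_{Q_s}\big)\to\alpha(\lambda)\quad\text{as }(s,\mu)\to(\infty,\lambda).\tag{A.4}$$

Let $\eta^\rho$ be a Poisson process of intensity $\rho$ on $Q_s$, and put $f_s(\rho)=s^{-2}EV_\lambda(\eta^\rho)$. Differentiating the Poisson probabilities gives
$$f_s'(\rho)=(\rho s^2)^{-1}\operatorname{Cov}\big(V_\lambda(\eta^\rho),\#\eta^\rho\big).$$
We also have the scaling identity
$$V_\lambda(\omega)=\rho^{-1/2}V_{\lambda\sqrt\rho}(\sqrt\rho\,\omega),\tag{A.5}$$
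and $\sqrt\rho\,\eta^\rho$ has intensity one on $Q_{s\sqrt\rho}$. Thus (A.4) implies $f_s'(\rho)\to\alpha(\lambda)$ as $(s,\rho)\to(\infty,1)$.

Let $f(\rho)=\sqrt\rho\,p(\lambda\sqrt\rho)$. By (A.5) and Lemma A.3, $f_s=f+O(1/s)$ uniformly near $1$. For small $t\ne0$, take $s=t^{-2}$. The mean value theorem gives a point $\rho_t$ between $1$ and $1+t$ with
$$\frac{f(1+t)-f(1)}t=f_s'(\rho_t)+O(|t|).$$
The right side tends to $\alpha(\lambda)$ as $t\to0$ from either side. So $p$ is differentiable at $\lambda$, and
$$\alpha(\lambda)=\tfrac12\big(p(\lambda)+\lambda p'(\lambda)\big).\tag{A.6}$$
A differentiable convex function has a continuous derivative.

*Part 2.* Fix $\lambda>\lambda_c$ and $0<t<1$. Put $\lambda_\pm=(1\pm t)\lambda$ and
$$\Delta(\omega)=V_{\lambda_+}(\omega)+V_{\lambda_-}(\omega)-2V_\lambda(\omega).$$
It suffices to prove that $p(\lambda_+)+p(\lambda_-)>2p(\lambda)$.

Choose $\mu$ with $(1-t)\mu<\lambda_c<\mu$. The function $p$ vanishes on $[(1-t)\mu,\lambda_c]$ and is positive at $\mu$. It is therefore not affine on $[(1-t)\mu,(1+t)\mu]$, and
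$$\kappa=p((1+t)\mu)+p((1-t)\mu)-2p(\mu)>0.$$
Let $\omega$ be Poisson with intensity $\rho=(\mu/\lambda)^2$ on a square $B$ of side $\ell$. By (A.5) and Lemma A.3, $\Delta(\omega)/\ell^2\to\sqrt\rho\,\kappa$ in probability as $\ell\to\infty$.

Fix $\ell\ge1$ large enough that $P\{\Delta(\omega)\ge43\ell\}>0$. By Lemma A.4, we may also arrange the following. For all large multiples $s$ of $\ell$, an optimal cycle $\gamma$ for $V_\lambda(\eta_{Q_s})$ misses an expected proportion at most $1/4$ of the squares of side $\ell$ that partition $Q_s$. Then fix $H$ with $P\{V_\lambda(\eta_B)>H\}\le1/4$.

Call a configuration $\omega'$ in $B$ *special* if
$$\Delta(\omega')\ge35\ell\quad\text{and}\quad V_\lambda(\omega')>H+17\ell.$$
We claim that $a=P\{\eta_B\text{ is special}\}$ is positive. Form $\omega'$ by adding to $\omega$ a set of $M$ independent uniform points in a disc of diameter $1/M$ inside $B$. These points can all be added to any cycle in $B$ at a cost of at most $1+2\sqrt2\,\ell\le4\ell$. So for every prize $\beta$,
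$$V_\beta(\omega)+\beta M-4\ell\le V_\beta(\omega')\le V_\beta(\omega)+\beta M.$$
In particular $\Delta(\omega')\ge\Delta(\omega)-8\ell$. For large $M$, the configuration $\omega'$ is therefore special with positive probability. Its law is absolutely continuous with respect to that of $\eta_B$, which proves the claim.

Next we show that $\gamma$ visits a positive density of special squares. Write $\eta$ for the process in $Q_s$, and resample $B$ to obtain $\eta^B$. Suppose that $\gamma$ visits $B$, that $V_\lambda(\eta_B)\le H$, and that the new configuration $\eta'_B$ is special. Lemma A.2 gives
$$V_\lambda(\eta^B)\ge V_\lambda(\eta)+V_\lambda(\eta'_B)-V_\lambda(\eta_B)-17\ell>V_\lambda(\eta)\ge V_\lambda(\eta\setminus B).$$
Hence every optimal cycle for $\eta^B$ visits $B$. The probability of the supposed event, averaged over $B$, is at least $a/2$. Since $\eta^B$ has the law of $\eta$, the family $\mathcal A$ of special squares visited by $\gamma$ satisfies $E\#\mathcal A\ge as^2/(2\ell^2)$.

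Apply Lemma A.1(2) to $\mathcal A$, once for each of the prizes $\lambda_\pm$:
$$V_{\lambda_\pm}(\eta)\ge\Pi_{\lambda_\pm}(\gamma)+\sum_{B\in\mathcal A}\big(V_{\lambda_\pm}(\eta_B)-\Pi_{\lambda_\pm}(\gamma;B)-9\ell\big).$$
Add the two inequalities. The profits of $\gamma$ are affine in the prize, so Lemma A.1(1) gives
$$\Delta(\eta)\ge\sum_{B\in\mathcal A}\big(\Delta(\eta_B)-34\ell\big)\ge\ell\,\#\mathcal A.$$
Take expectations, divide by $s^2$, and let $s\to\infty$. We obtain
$$p(\lambda_+)+p(\lambda_-)-2p(\lambda)\ge a/(2\ell)>0.$$

*Part 3.* By convex duality, $\lambda\in\partial F(\delta)$ if and only if $\delta\in\partial p(\lambda)$. All slopes of $F$ on $(0,1)$ are at least $\lambda_c>0$. A linear piece of $F$ would thus give a corner of $p$ in $(0,\infty)$, contrary to part 1.

By parts 1 and 2, $p'$ is continuous and strictly increasing on $[\lambda_c,\infty)$, with $p'(\lambda_c)=0$. It tends to $1$ at infinity, because $\lambda-F(1)\le p(\lambda)\le\lambda$. So for each $\delta\in(0,1)$, the set $\partial F(\delta)$ is the single point $(p')^{-1}(\delta)$. ∎

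**Proof of Corollary 3.3.** Fix $0<\varepsilon<\lambda$, write $\ell=\ell_n$, and define $g_\pm$ by (4). Put
$$d_B=8\ell+\sum_\pm\big|V_{\lambda\pm\varepsilon}(\zeta_n\cap B)-p(\lambda\pm\varepsilon)\ell^2\big|.$$
Lemma A.3 and the coupling in its proof give $E\sum_Bd_B\le Cn/\ell+C\sqrt n=o(n)$. Applying Lemma A.1(1) with both prizes $\lambda\pm\varepsilon$ gives
$$\Pi_\lambda(\gamma_n;B)+\varepsilon\big|N(\gamma_n;B)-p'(\lambda)\ell^2\big|\le\big(p(\lambda)+\max_\pm g_\pm(\varepsilon)\big)\ell^2+d_B.$$
Sum over $B$, and use $\Pi_\lambda(\gamma_n)=np(\lambda)+o_P(n)$. The quantity in the corollary is then at most $\max_\pm g_\pm(\varepsilon)/\varepsilon+o_P(1)$. Since $p$ is differentiable, $g_\pm(\varepsilon)=o(\varepsilon)$ as $\varepsilon\to0$. ∎

The passage from Poisson to fixed sample size is standard; see Kesten and Lee (1996). Bounded increments allow a short argument.

**Lemma A.7.** *Let $H_n$ be functionals with increments bounded by $\Lambda$, and write $\eta$ for the process in $Q_{\sqrt n}$. Suppose that*
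$$n^{-1/2}\big(H_n(\eta)-EH_n(\eta),\ \#\eta-n\big)\Rightarrow(\sigma Z+\alpha Z',Z'),$$
*where $Z,Z'$ are independent standard normal variables and $\sigma\ge0$. Then $n^{-1}\operatorname{Var}H_n(\zeta_n)\to\sigma^2$ and $n^{-1/2}(H_n(\zeta_n)-EH_n(\zeta_n))\Rightarrow\sigma Z$.*

*Proof.* Let $\zeta_n$ and $\eta$ be the first $n$ and the first $\nu$ terms of one sequence of uniform points, where $\nu$ is an independent Poisson variable with mean $n$. Put
$$T_n=\frac{H_n(\zeta_n)-EH_n(\eta)}{\sqrt n},\qquad T_n'=\frac{H_n(\eta)-EH_n(\eta)}{\sqrt n}.$$
Then $|T_n-T_n'|\le\Lambda|\nu-n|/\sqrt n$.

Let $h$ be bounded and $1$-Lipschitz, and let $A=\{|\nu-n|\le\theta\sqrt n\}$ with $\theta>0$. Since $T_n$ is independent of $A$,
$$|Eh(T_n)-E[h(T_n')\mid A]|\le\Lambda\theta.$$
The conditional expectation converges to $E[h(\sigma Z+\alpha Z')\mid|Z'|\le\theta]$, which is within $|\alpha|\theta$ of $Eh(\sigma Z)$. Letting $\theta\to0$ gives $T_n\Rightarrow\sigma Z$.

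By Lemma A.3, $T_n'$ is bounded in $L^4$, and hence so is $T_n$. Therefore $ET_n\to0$ and $ET_n^2\to\sigma^2$. ∎

**Proof of Theorem 4.1.** Lemma A.6, formula (A.6) and Lemma A.7 give the existence of $\tau^2$ and part 2, with $\sigma^2=\tau^2-\alpha^2$.

For continuity, let $\lambda_i\to\lambda$. Choose $s_i\to\infty$ such that $s_i^{-2}\operatorname{Var}V_{\lambda_i}(\eta_{Q_{s_i}})-\tau^2(\lambda_i)\to0$. Theorem 3.1(2), with a single square, gives $\tau^2(\lambda_i)\to\tau^2(\lambda)$. The function $\alpha$ is continuous by (A.6).

For positivity we condition on blocks, in the manner of Avram and Bertsimas (1993). Write $\eta$ for the process in $Q_s$, and let $T=V_\lambda(\eta)-\alpha\#\eta$. Then $s^{-2}\operatorname{Var}T\to\sigma^2$. Since $\alpha>0$, we can fix $\ell$ such that $M=\lfloor\ell/(2\lambda)\rfloor^2$ satisfies $\alpha M\ge\lambda+17\ell+1$. Let $s$ be a multiple of $\ell$, and partition $Q_s$ into squares $B$ of side $\ell$. By independence,
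$$\operatorname{Var}T\ge\sum_B\operatorname{Var}E[T\mid\eta_B].$$

Let $A_0$ be the event that $\eta_B$ is empty. Let $A_1$ be the event that it consists of exactly $M$ points whose mutual distances exceed $\lambda$. Both have positive probability, not depending on $B$ or $s$.

On $A_1$, every cycle in $\eta_B$ with at least two points has negative profit, so $V_\lambda(\eta_B)=\lambda$. Lemma A.2 then gives
$$T\le V_\lambda(\eta\setminus B)+\lambda+17\ell-\alpha M\le V_\lambda(\eta\setminus B)-1.$$
On $A_0$ we have $T=V_\lambda(\eta\setminus B)$. Thus the values of $E[T\mid\eta_B]$ on the two events differ by at least one, and its variance is at least $P(A_0)P(A_1)$. Hence $\sigma^2\ge\ell^{-2}P(A_0)P(A_1)>0$. ∎

**Proof of Theorem 4.2.** Write $k=k_n$ and $\varepsilon=\varepsilon_n$, and take $n$ large. Partition $Q_{\sqrt n}$ into squares $B$ of side $\ell=\sqrt n/\lfloor n^{3/8}\rfloor$, so that $n^{1/8}\le\ell\le2n^{1/8}$. Let $G_n$ be the event that, for every $B$ and every $\mu\in\{\lambda-\varepsilon,\lambda,\lambda+\varepsilon\}$,
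$$\#(\zeta_n\cap B)\le2\ell^2,\qquad\big|V_\mu(\zeta_n\cap B)-p(\mu)\ell^2\big|\le\ell^{3/2}.$$
For the Poisson process, Lemma A.3 and a union bound show that these conditions fail with probability $O(n^{-a})$ for every $a$. Conditioning on having exactly $n$ points costs a factor $O(\sqrt n)$. So $P(G_n^c)=O(n^{-a})$ for every $a$ as well.

Work on $G_n$, and let $\gamma$ be optimal for $U_{\varphi_n}(\zeta_n)$.

*Step 1: $\gamma$ visits every square.* Otherwise there is an unvisited square $B$ such that either $\gamma$ is empty or $B$ shares a side with a visited square. Join an optimal cycle for $V_{\lambda-\varepsilon}(\zeta_n\cap B)$ to $\gamma$, at an extra length of at most $5\ell$. The increments of $\varphi_n$ are at least $\lambda-\varepsilon$, so the objective increases by at least
$$p(\lambda-\varepsilon)\ell^2-\ell^{3/2}-5\ell.$$
This is positive for large $n$, because $\lambda>\lambda_c$ by Theorem 3.2. That contradicts optimality.

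*Step 2: $|N(\gamma)-k|\le2\ell^2$.* Suppose not. Use the upper sign below if $N(\gamma)<k-2\ell^2$, and the lower sign if $N(\gamma)>k+2\ell^2$.

Replacing the part of $\gamma$ in one square changes $N(\gamma)$ by at most $2\ell^2$, so the count stays on the same side of $k$. On that side the objective is $\Pi_{\lambda\pm\varepsilon}$ plus a constant. By Step 1, Lemma A.1(2) and optimality, every $B$ satisfies
$$\Pi_{\lambda\pm\varepsilon}(\gamma;B)\ge p(\lambda\pm\varepsilon)\ell^2-\ell^{3/2}-9\ell.$$
Lemma A.1(1) gives $\Pi_\lambda(\gamma;B)\le p(\lambda)\ell^2+\ell^{3/2}+8\ell$. Subtracting, and using $p'(\lambda)=\delta$, we find
$$\pm\varepsilon\big(N(\gamma;B)-\delta\ell^2\big)\ge g_\pm(\varepsilon)\ell^2-3\ell^{3/2}.$$
Sum over $B$ and apply (5). Since $\varepsilon\le1$,
$$\pm\varepsilon\big(N(\gamma)/n-\delta\big)>|k/n-\delta|\ge\pm\varepsilon(k/n-\delta).$$
Thus $\pm(N(\gamma)-k)>0$, which is a contradiction in both cases.

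*Step 3: correcting the count.* If $N(\gamma)>k$, delete points from $\gamma$. If $N(\gamma)<k$, insert any $k-N(\gamma)$ unvisited points. By Step 1, each insertion costs at most $2\sqrt2\,\ell$. Therefore
$$\lambda k-L(\zeta_n,k)\ge\Pi_\lambda(\gamma)-2\ell^2(\lambda+3\ell)\ge U_{\varphi_n}(\zeta_n)-Cn^{3/8}.$$
The reverse inequality $\lambda k-L(\zeta_n,k)\le U_{\varphi_n}(\zeta_n)$ always holds. On $G_n^c$ the difference is at most $Cn^{3/2}$, so this event contributes $o(1)$ to the $L^2$ norm. ∎

**Proof of Theorem 4.3.** Choose $\varepsilon_n$ and $\varphi_n$ as in Theorem 4.2, and let $H_n=U_{\varphi_n}-V_\lambda$. Theorem 3.1(2), with a single square, gives $\operatorname{Var}H_n(\eta_{Q_{\sqrt n}})=o(n)$. Lemma A.7, with $\sigma=\alpha=0$, then gives $\operatorname{Var}H_n(\zeta_n)=o(n)$. By Theorem 4.2,
$$L_n+V_\lambda(\zeta_n)=\lambda k_n-H_n(\zeta_n)+O(n^{3/8})\quad\text{in }L^2.$$
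This proves part 1. Parts 2 and 3 follow from part 1 and Theorem 4.1. ∎

**Proof of Corollary 4.4.** Since $F$ is strictly increasing, (A.1) gives $k_n/n\to\delta$. Let $k_n'=k_n+O(\sqrt n)$ be integers, and choose $\varepsilon_n\to0$ satisfying (5) for both sequences. The two penalized values differ by at most $\varepsilon_n|k_n'-k_n|$. Theorem 4.2 therefore gives
$$L(\zeta_n,k_n')-L(\zeta_n,k_n)=\lambda(k_n'-k_n)+o(\sqrt n)\quad\text{in }L^2.$$
Taking $k_n'=k_n+1$ shows that $EL(\zeta_n,k_n)=bn+o(\sqrt n)$. Now take $k_n'=\lceil k_n+x\sqrt n\rceil$ for a fixed real $x$. By Theorem 4.3,
$$P\{M_n(b)-k_n\ge x\sqrt n\}=P\{L(\zeta_n,k_n')\le bn\}\to P\{\sigma(\lambda)Z+\lambda x\le0\}.$$
The limit equals $P\{\lambda^{-1}\sigma(\lambda)Z\ge x\}$. ∎
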